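# Resonances for three-body Hamiltonians: meromorphic extension in rank two and natural boundaries in higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the resolvent of three quantum particles on a line extends meromorphically to all sheets of an explicit branched covering of $\mathbb C^\times$. The masses are arbitrary, and the pair potentials are arbitrary bounded real functions decaying faster than every exponential. The covering is ramified only at the eigenvalues and resonances of the two-body subsystems, and the residue operators have finite rank. The result holds for every finite arrangement of collision lines in a plane. We then show that it fails for particles in $\mathbb R^d$, $d\ge2$. For three identical particles and every bounded, radial, compactly supported pair potential with a bound state, the resolvent has a natural boundary along an explicit interval of the second sheet.

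## Introduction

The resolvent of a self-adjoint operator becomes unbounded as the spectral parameter approaches the continuous spectrum. Its matrix coefficients between compactly supported functions may nevertheless extend across the spectrum. The poles of the extension are the resonances, and they describe the decaying states of the system. Before resonances can be located or counted, one has to know on which Riemann surface the extension lives.

For two particles with a compactly supported interaction the answer is classical. The resolvent is meromorphic on the Riemann surface of the square root of the energy in odd dimensions, and on that of its logarithm in even dimensions; see e.g. [DZ19]. For three particles the total potential does not decay along the collision planes, and every eigenvalue or resonance of a pair may create a branch point. The general results in this case cover only part of a Riemann surface. Balslev and Combes [BC71] used complex scaling to treat dilation analytic potentials, and Gérard [Ge93] reduced the hypothesis to analyticity near infinity. The region obtained in this way is limited by the available scaling angles. Starting from Faddeev's equations [Fa65], Motovilov [Mo97] expressed the resolvent on certain domains of unphysical sheets in terms of truncated scattering matrices.

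The same problem arises on Riemannian symmetric spaces of the noncompact type, whose radial Laplacians are many-body Hamiltonians. Mazzeo and Vasy [MV05] extended their resolvents by complex scaling with angles less than $\pi/2$. This stops at the real half-line lying below the spectrum on the second sheet. Hilgert, Pasquale and Przebinda [HPP17a] crossed this half-line for $\mathrm{SL}(3,\mathbb R)/\mathrm{SO}(3)$, whose radial Laplacian is an integrable system of three particles on a line. They found that the resolvent is meromorphic there on a surface built from one square root for each rank-one resonance. Further spaces of rank two are treated in [HPP16, HPP17b]. These proofs start from the explicit Plancherel density. They leave open whether the surface is a product of integrability or a general feature of three-body systems.

We show that, for rapidly decaying interactions, the answer depends on the dimension $d$ in which the particles move. Let first $d=1$, and write the energy as $-\lambda^2$. Let $P$ be the set of poles of the two-body problems in this variable. Let $\mathcal M$ be the Riemann surface on which $\log\lambda$ and the functions $\operatorname{arccosh}(k/\lambda)$, $k\in P$, are single-valued. Our first main result, Theorem 8, says that the three-body resolvent is meromorphic on the whole of $\mathcal M$. No symmetry, smallness or analyticity of the potentials is needed. The residue operators have finite rank (Proposition 10). The theorem applies in particular to perturbations of the Laplacian of $\mathrm{SL}(3,\mathbb C)/\mathrm{SU}(3)$ which do not decay along the walls (Corollary 9).

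Our second main result, Theorem 15, shows that no such surface exists in general when $d\ge2$. Consider three identical particles with a bounded, radial, compactly supported pair potential whose two-body ground state energy is $-\kappa^2<0$. On the second sheet attached to the threshold $-\kappa^2$, the resolvent extends up to both sides of the interval
$$-4\kappa^2<E\le-\tfrac43\kappa^2 .$$
It does not extend meromorphically through any point of this interval. Thus the half-line crossed in [HPP17a] carries a natural boundary for the three-body problem in $\mathbb R^3$.

Both proofs use Faddeev's equations. For $d=1$ we parametrize momenta by a hyperbolic angle, as in Sommerfeld's theory of diffraction and much as in the polar coordinates of [HPP17a]. The singularities of the kernel then become translations by a discrete semigroup. We integrate over a line together with finitely many circles, whose radii increase along the semigroup. Nested contours are familiar from integrable models [HO97, BC14]. Here the radii are taken to be powers of a local coordinate on $\mathcal M$, which shows that a pinch of the contour produces at most a pole.

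For $d\ge2$ the interval above is the one-particle exchange cut known from neutron–deuteron scattering. Each partial wave extends through it, but the poles of different partial waves accumulate at all of its points. The idea that zeros of partial waves can create a natural boundary on an unphysical sheet goes back to Freund and Karplus [FK61], who considered relativistic two-body amplitudes.

### Notation

We write $\mathbb C^\times=\mathbb C\setminus\{0\}$. Euclidean inner products $\langle\cdot,\cdot\rangle$ are extended bilinearly, and $A^t$ is the transpose of an operator $A$ for the bilinear pairing $\int fg$. The open disc with center $z$ and radius $r$ is $D(z,r)$. The letter $\chi$ denotes the characteristic function of a ball $\mathsf B$ centered at the origin of the configuration space.

## 1. Preliminaries

### 1.1. Three-body Hamiltonians

Let $X=\mathbb R^2\otimes\mathbb R^d$. Fix unit vectors $e_1,\dots,e_N\in\mathbb R^2$, $N\geq 2$, no two of which are proportional. Let $\nu_a$ be the rotation of $e_a$ by $\pi/2$. For each $a$, a point of $X$ is written
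$$x=e_a\otimes y_a+\nu_a\otimes x_a\qquad(x_a,y_a\in\mathbb R^d).$$
For $a\ne b$ the pair $(x_a,x_b)$ is also a linear coordinate system on $X$. We consider
$$H=-\Delta+\sum_{a=1}^NV_a(x_a),\tag{1}$$
where the $V_a$ are real measurable functions such that
$$e^{r|\cdot|}V_a\in L^\infty(\mathbb R^d)\qquad\text{for all }r>0.\tag{2}$$

Three particles in $\mathbb R^d$ with arbitrary masses give an operator (1) with $N=3$, once the center of mass is removed. For equal masses the $e_a$ can be taken at mutual angles $2\pi/3$. We call the case $d=1$ the case of *rank two*.

### 1.2. Meromorphic families of operators

A meromorphic family of bounded operators is *finitely meromorphic* if its Laurent coefficients of negative order have finite rank. Sums and products of such families are finitely meromorphic. We use the following form of the analytic Fredholm theorem ([GS71]; see also [DZ19, Appendix C]).

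*If $K$ is a finitely meromorphic family of compact operators on a connected Riemann surface, and $1+K$ is invertible at some point, then $(1+K)^{-1}$ is finitely meromorphic.*

For a Hilbert–Schmidt operator $K$, the regularized determinant $\det_2(1+K)$ depends holomorphically on $K$. It is nonzero exactly when $1+K$ is invertible, and it is determined by the numbers $\operatorname{tr}K^n$, $n\ge2$. See [Si05, Chapter 9].

A family $R:L^2_{\rm comp}(X)\to L^2_{\rm loc}(X)$ is called (finitely) meromorphic if $\chi R\chi$ has this property for every $\chi$.

### 1.3. Faddeev's formula for the resolvent

Let $R(E)$, $R_0(E)$ and $R_a(E)$ be the resolvents of $H$, $-\Delta$ and $-\Delta+V_a(x_a)$ on $L^2(X)$, so that $R(E)=(H-E)^{-1}$. Let $\Sigma\le0$ be the smallest point of the spectra of the operators $-\Delta+V_a(x_a)$.

Write $V_a=\varepsilon_aw_a^2$, with $w_a=|V_a|^{1/2}$ and $\varepsilon_a=\operatorname{sign}V_a$. Set $\mathcal H=L^2(X)^N$ and $Jf=(w_af)_a$. For $E\notin[\Sigma,\infty)$ define operators on $\mathcal H$ by
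$$(\mathbf Gg)_a=\sum_{b\ne a}w_aR_0w_b\,g_b,\qquad(\mathbf Tg)_a=T_ag_a,$$
where
$$T_a=\varepsilon_a-\varepsilon_aw_aR_aw_a\varepsilon_a=(1+\varepsilon_aw_aR_0w_a)^{-1}\varepsilon_a.\tag{3}$$
The second equality follows from the resolvent identity. Both $\mathbf G$ and $\mathbf T$ equal their transposes.

**Lemma 1** (Faddeev). *If $\operatorname{Re}E$ is sufficiently negative, then $\|\mathbf{GT}\|<1$ and*
$$R=R_0-R_0J^t\mathbf MJR_0,\qquad\text{where}\quad\mathbf M=\mathbf T(1+\mathbf{GT})^{-1}=(1+\mathbf{TG})^{-1}\mathbf T.\tag{4}$$

*Proof.* As $\operatorname{Re}E\to-\infty$, we have $\|\mathbf G\|\to0$, while $\mathbf T$ stays bounded. For $f\in L^2(X)$ put $g_a=\varepsilon_aw_aRf$. Then $Rf=R_0f-R_0J^tg$. Multiplying by $\varepsilon_aw_a$ and using (3), we get $g=\mathbf T(JR_0f-\mathbf Gg)$. Hence $g=\mathbf MJR_0f$. ∎

## 2. The Riemann surface in rank two

In this section and the next, $d=1$ and $E=-\lambda^2$.

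### 2.1. Hyperbolic coordinates

Let $r_0(k)$ be the operator on the line with kernel $e^{-k|x-x'|}/(2k)$. By (2), the Hilbert–Schmidt operator $w_ar_0(k)w_a$ is holomorphic in $k\in\mathbb C$, apart from a simple pole of rank at most one at $0$. Therefore
$$\mathsf t_a(k)=(1+\varepsilon_aw_ar_0(k)w_a)^{-1}\varepsilon_a$$
is a finitely meromorphic family on $L^2(\mathbb R)$. It is bounded for large $\operatorname{Re}k$.

Let $P$ consist of $0$ and the poles of $\mathsf t_1,\dots,\mathsf t_N$. This is a closed discrete subset of $\mathbb C$. Its points with $\operatorname{Re}k>0$ correspond to negative eigenvalues $-k^2$ of the operators $-d^2/dx^2+V_a$, so there are finitely many of them. The other poles are the two-body resonances.

Fix $\lambda_0>0$ so large that $P\subset\{\operatorname{Re}k<\lambda_0\}$ and Lemma 1 applies near $-\lambda_0^2$. We also require $-\lambda_0\notin P$.

Let $\lambda$ be real and close to $\lambda_0$. In the $a$-th component of $\mathcal H$, take the Fourier transform in $y_a$, with dual variable $p$. Substitute
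$$p=\lambda\sinh u,\qquad k=\sqrt{p^2+\lambda^2}=\lambda\cosh u,\qquad dp=\lambda\cosh u\,du.\tag{5}$$
The components of $g\in\mathcal H$ become functions of $u\in\mathbb R$ with values in $L^2(\mathbb R)$. The operators $\mathbf T$, $\mathbf G$, $\mathbf C=JR_0\chi$ and $\mathbf A=\chi R_0J^t$ take the form
$$\begin{aligned}(\mathbf Tg)_a(u)&=\mathsf t_a(k)g_a(u),&(\mathbf Gg)_a(u)&=\sum_{b\ne a}\int G_{ab}(u,u')g_b(u')\,dp',\\(\mathbf Cf)_a(u)&=C_a(u)f,&\mathbf Ag&=\sum_a\int A_a(u)g_a(u)\,dp.\end{aligned}\tag{6}$$
Here
$$C_a(u)f=w_ar_0(k)\int e^{-ipy}(\chi f)(ye_a+\cdot\,\nu_a)\,dy,\qquad A_a(u)g=\frac{\chi}{2\pi}\,e^{ipy_a}\,(r_0(k)w_ag)(x_a).$$

To compute $G_{ab}$, let $\omega_{ab}\in(0,\pi)$ be the angle between $e_a$ and $e_b$. Define $\xi\in\mathbb C^2$ by $\langle\xi,e_a\rangle=p$ and $\langle\xi,e_b\rangle=p'$. In the Fourier integral for $R_0$, replace the variable $\langle\xi,\nu_a\rangle$ by $p'$. This shows that $G_{ab}(u,u')$ is the operator of rank at most one with kernel
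$$\frac{w_a(x)e^{i\langle\xi,\nu_a\rangle x}\;w_b(x')e^{-i\langle\xi,\nu_b\rangle x'}}{2\pi\sin\omega_{ab}\,\big(\langle\xi,\xi\rangle+\lambda^2\big)}.\tag{7}$$

All these expressions are meromorphic in $\lambda\in\mathbb C^\times$ and $u,u'\in\mathbb C$. The functions $\mathsf t_a$, $A_a$ and $C_a$ are singular only where $\lambda\cosh u\in P$.

Let $\Omega$ be the additive semigroup generated by the numbers $\omega_{ab}$ and $\pi-\omega_{ab}$. It is a closed discrete subset of $(0,\infty)$ containing $\pi$. Set $\omega_0=\min\Omega$.

**Lemma 2.** *We have*
$$\langle\xi,\xi\rangle+\lambda^2=\frac{\lambda^2}{\sin^2\omega_{ab}}\big(\cosh(u-u')-\cos\omega_{ab}\big)\big(\cosh(u+u')+\cos\omega_{ab}\big).\tag{8}$$
*Hence $G_{ab}(u,u')$ is singular only where $u'\in\pm u\pm i\Omega$, the two signs being independent.*

*Proof.* Write $\omega=\omega_{ab}$. Then $\sin^2\omega\,\langle\xi,\xi\rangle=p^2+p'^2-2pp'\cos\omega$. The product of the two brackets in (8) equals
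$$\sinh^2u+\sinh^2u'-2\cos\omega\sinh u\sinh u'+\sin^2\omega .$$
This proves (8). The zeros are given by $u'-u\in\pm i\omega+2\pi i\mathbb Z$ and $u'+u\in\pm i(\pi-\omega)+2\pi i\mathbb Z$. Both sets lie in $\pm i\Omega$. ∎

### 2.2. The surface $\mathcal M$

For $k\in P$ consider the equation
$$\lambda\cosh\beta=k.\tag{9}$$
If $\beta$ is one holomorphic solution near $\lambda_0$, the others are $\pm\beta+2\pi in$, $n\in\mathbb Z$. None of them is real at $\lambda_0$. Let $\mathcal B$ be the set of all solutions, for all $k\in P$, with $\operatorname{Im}\beta(\lambda_0)>0$. Let $\tau=\log\lambda$ be the branch which is real at $\lambda_0$.

These germs extend along all paths in $\mathbb C\setminus(P\cup-P)$. Take the smallest connected covering of this set on which they are all single-valued. The monodromy around a nonzero point of $P\cup-P$ has order two. Adding the corresponding ramification points, we obtain a connected Riemann surface $\mathcal M$ and a branched covering
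$$\lambda:\mathcal M\to\mathbb C^\times,$$
with a base point $m_0$ above $\lambda_0$. The functions $\tau$ and $\beta\in\mathcal B$ are holomorphic on $\mathcal M$. Set
$$\mathcal U=\{\beta+i\omega;\ \beta\in\mathcal B,\ \omega\in\Omega\cup\{0\}\},$$
and, for $m\in\mathcal M$,
$$\mathcal U(m)=\{\beta(m);\ \beta\in\mathcal U\},\qquad\mathcal S(m)=\mathcal U(m)\cup-\mathcal U(m).$$
Every $u$ with $\lambda(m)\cosh u\in P$ belongs to $\mathcal S(m)$. The elements of $\mathcal U$ start above the contour of integration, and we have to keep them on that side.

**Lemma 3.** *Let $\mathcal K\subset\mathcal M$ be compact and let $r>0$. With finitely many exceptions, each $\beta\in\mathcal U$ satisfies one of the following conditions on all of $\mathcal K$:*

*(a) $\operatorname{Im}\beta>r$;*

*(b) for one choice of the sign, $\pm\operatorname{Re}\beta>r$ and $\operatorname{Im}\beta>1\mp\operatorname{Im}\tau$.*

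*Proof.* We may assume that $\mathcal K$ is connected and contains $m_0$. Let $\beta\in\mathcal B$ solve (9). As $|k|\to\infty$, we have $|\operatorname{Re}\beta|\to\infty$ uniformly on $\mathcal K$, so $\operatorname{Re}\beta$ has a constant sign $\pm$ there. The identity
$$e^{\tau\pm\beta}=\frac{2k}{1+e^{\mp2\beta}}$$
shows that $\tau\pm\beta$ varies by $o(1)$ on $\mathcal K$.

For large $|k|$ we have $\operatorname{Re}k\le0$, which forces $\operatorname{Im}\beta(m_0)\ge\pi/2$. Hence $\operatorname{Im}\beta\pm\operatorname{Im}\tau\ge\pi/2-o(1)$ on $\mathcal K$. Thus (b) holds for $\beta$ and its translates by $i\Omega$, except for finitely many $k$.

Since $2\pi\in\Omega$, the elements of $\mathcal U$ arising from a fixed $k$ are the translates of two functions by $i(\Omega\cup\{0\})$. All but finitely many of them satisfy (a). ∎

We call $m\in\mathcal M$ *regular* if $\mathcal U(m)\cap-\mathcal U(m)=\emptyset$.

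**Corollary 4.** *Each $\mathcal S(m)$ is closed and discrete in $\mathbb C$. The nonregular points form a closed discrete subset of $\mathcal M$.*

*Proof.* By Lemma 3, only finitely many $\beta\in\mathcal U$ take a value in a given bounded set at some point of $\mathcal K$. This gives the first claim.

Take $r>\max_{\mathcal K}|\operatorname{Im}\tau|$. If $\beta$ and $\beta'$ both satisfy (a) or (b), then $\beta+\beta'$ has no zero in $\mathcal K$. So if $\beta+\beta'$ has a zero in $\mathcal K$, one of the two functions is exceptional. The other then belongs to a finite set as well, by the previous paragraph. Finally, $\beta+\beta'$ is not identically zero, because its imaginary part is positive at $m_0$. ∎

## 3. Meromorphic extension

### 3.1. Deformation of the contour

Fix $m\in\mathcal M$. An *admissible graph* is a curve $\mathcal C=\{s+ih(s);\ s\in\mathbb R\}$ disjoint from $\mathcal S(m)$, where $h$ is a smooth real function such that
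$$h(s)=\mp\operatorname{Im}\tau(m)\ \text{ for large }\pm s,\qquad\sup_s|h(s)+h(-s)|<\omega_0/2.\tag{10}$$
We orient it from left to right. The curve $-\mathcal C$ is admissible too.

Let $h$ satisfy (10). By Lemma 3, all but finitely many points of $\mathcal U(m)$ lie at height at least $1$ above its graph, and all but finitely many points of $-\mathcal U(m)$ lie at least $1$ below it. A small compactly supported change of $h$ therefore makes the graph admissible.

Let $F$ be the finite set of points of $\mathcal U(m)$ which lie below $\mathcal C$ or below $-\mathcal C$. Let $\delta>0$ be the smallest of the numbers
$$\operatorname{dist}(\mathcal C,\mathcal S(m))\qquad\text{and}\qquad\operatorname{dist}(\beta,\mathcal S(m)\setminus\{\beta\})\quad(\beta\in F).$$

Suppose now that $m$ is regular. A *system of radii* is a function $\rho:F\to(0,\delta/2)$ such that
$$\rho(\beta)<\rho(\beta')\qquad\text{whenever }\beta'\in\beta+i\Omega.\tag{11}$$
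The associated *contour* is
$$\Gamma=\mathcal C+\sum_{\substack{\beta\in F\\ \beta\text{ below }\mathcal C}}\partial D(\beta,\rho(\beta))-\sum_{\substack{\beta\in F\\-\beta\text{ above }\mathcal C}}\partial D(-\beta,\rho(\beta)).\tag{12}$$
It is the oriented boundary of the region above $\mathcal C$, with the discs of the first sum added and those of the second sum removed. Let $n_\Gamma$ be the characteristic function of this region, defined off $\Gamma$. Then
$$n_\Gamma=1\ \text{ on }\mathcal U(m),\qquad n_\Gamma=0\ \text{ on }-\mathcal U(m).\tag{13}$$

Let $\Gamma'$ be a second contour at $m$, with data $h',F',\delta',\rho'$. We call $\Gamma$ and $\Gamma'$ *adjacent* if the following conditions hold:

- $\sup|h-h'|<\omega_0/2$;
- all radii are less than $\min(\delta,\delta')/2$;
- every radius assigned by $\rho$ or $\rho'$ to a point $\beta$ is smaller than every radius assigned by $\rho$ or $\rho'$ to a point of $\beta+i\Omega$.

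Each contour is adjacent to itself.

**Lemma 5.** *Let $\Gamma$ and $\Gamma'$ be adjacent. Suppose that $u$ or $-u$ lies on $\Gamma'$, and let $\omega\in\Omega$. Then the points $u\pm i\omega$ do not lie on $\Gamma$, and*
$$n_\Gamma(u+i\omega)=1,\qquad n_\Gamma(u-i\omega)=0.$$

*Proof.* Any two of the four graphs $\pm\mathcal C,\pm\mathcal C'$ are at vertical distance less than $\omega_0$.

Suppose first that $u\in\pm\mathcal C'$. Then $u+i\omega$ lies above $\mathcal C$. Since $-\mathcal U(m)$ is stable under translation by $-i\omega$, the distance from $u+i\omega$ to $-\mathcal U(m)$ is at least $\delta'$. So $u+i\omega$ lies outside the closures of the removed discs, and $n_\Gamma(u+i\omega)=1$. In the same way, $n_\Gamma(u-i\omega)=0$.

Suppose next that $|u-\beta|=\rho'(\beta)$ for some $\beta\in F'$. The point $u+i\omega$ is at distance $\rho'(\beta)$ from $\beta+i\omega\in\mathcal U(m)$. It lies on the same side of $\mathcal C$ as $\beta+i\omega$, and outside the closed discs of $\Gamma$ with other centers. If this side is the lower one, then $u+i\omega$ lies inside the disc centered at $\beta+i\omega$, whose radius is larger than $\rho'(\beta)$. In both cases $n_\Gamma(u+i\omega)=1$.

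Like $\beta$, the point $u$ lies below one of $\pm\mathcal C'$. So $u-i\omega$ lies below $\mathcal C$. Let $\beta_1\in F$. If $\beta_1+i\omega=\beta$, then $|u-i\omega-\beta_1|=\rho'(\beta)>\rho(\beta_1)$. Otherwise
$$|u-i\omega-\beta_1|\ge\delta'-\rho'(\beta)>\rho(\beta_1).$$
Hence $n_\Gamma(u-i\omega)=0$.

The case $|u+\beta|=\rho'(\beta)$ is the mirror image of the previous one under $u\mapsto-u$. ∎

We now define $\mathbf T,\mathbf G,\mathbf A,\mathbf C$ by (5) and (6), with $\lambda=\lambda(m)$ and with all integrals taken over $\Gamma$. The underlying Hilbert space is
$$\mathcal H_\Gamma=L^2\big(\Gamma,|dp|;L^2(\mathbb R)\big)^N.$$

On the two ends of $\mathcal C$ the number $\lambda e^{\pm u}$ is positive, by (10). Hence $\operatorname{Im}p$ is bounded on $\Gamma$, and $\operatorname{Re}k\sim|p|$ at infinity. The quadratic form $\langle\xi,\xi\rangle$ is positive definite for real $(p,p')$. Moreover, (8) has no zero on $\Gamma\times\Gamma$, by Lemmas 2 and 5. It follows that
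$$\|\mathsf t_a(k)\|\le C,\qquad\|A_a(u)\|+\|C_a(u)\|\le\frac C{1+|p|},\qquad\|G_{ab}(u,u')\|\le\frac C{1+|p|^2+|p'|^2}.\tag{14}$$
The last estimate also holds on $\Gamma\times\Gamma'$ when the two contours are adjacent. Thus the four operators are bounded. Since $G_{ab}(u,u')$ has rank at most one, $\mathbf G$ is Hilbert–Schmidt. Set
$$\mathcal D(m)=\det\nolimits_2(1+\mathbf{GT}),\qquad Q(m)=\mathbf{AT}(1+\mathbf{GT})^{-1}\mathbf C,\tag{15}$$
the second expression being defined when $\mathcal D(m)\ne0$.

**Proposition 6.** *For regular $m$, the quantities (15) do not depend on the contour.*

*Proof.* The function $z\mapsto\mathbf{AT}(1+z\mathbf{GT})^{-1}\mathbf C$ is meromorphic on $\mathbb C$, so it is determined by its Taylor series at $0$. It therefore suffices to consider
$$\operatorname{tr}(\mathbf{GT})^n\quad(n\ge2)\qquad\text{and}\qquad\mathbf{AT}(\mathbf{GT})^{n-1}\mathbf C\quad(n\ge1).$$
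These are finite sums of integrals over $(u_1,\dots,u_n)\in\Gamma^n$.

Let $\Gamma'$ be adjacent to $\Gamma$. We move the variables from $\Gamma$ to $\Gamma'$ one at a time. All intermediate integrals converge absolutely, by (14).

Fix all variables except $u_j$, each on $\Gamma$ or on $\Gamma'$. The integrand is meromorphic in $u_j\in\mathbb C$. Its poles lie in $\mathcal S(m)$ and in the sets $\pm u_l\pm i\Omega$, $l\ne j$. The difference $\Gamma-\Gamma'$ is a compact cycle with winding number $n_\Gamma-n_{\Gamma'}$. This number vanishes at all the poles, by (13) and Lemma 5. So the integral over $u_j$ is the same on $\Gamma$ and on $\Gamma'$.

It remains to join any two contours by a finite sequence of adjacent ones. For a fixed graph, the systems of radii form a convex set, and nearby systems give adjacent contours. Two admissible graphs with $\sup|h-h'|<\omega_0/2$ give adjacent contours if we use the radii $\epsilon e^{\operatorname{Im}\beta}$ for both, with $\epsilon$ small. Finally, the conditions (10) are convex. Hence any two admissible graphs are joined by finitely many such steps, after a small perturbation of the intermediate graphs. ∎

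### 3.2. Local meromorphic extension

The following lemma applies at every point of $\mathcal M$. This includes the ramification points and the nonregular points, where the contour is pinched.

**Lemma 7.** *Let $m_1\in\mathcal M$, and let $t$ be a local coordinate vanishing at $m_1$. For small $t\ne0$ there are contours $\Gamma_t$, and identifications of the spaces $\mathcal H_{\Gamma_t}$ with a fixed Hilbert space, such that $\mathbf{GT}$, $\mathbf{AT}$ and $\mathbf C$ are holomorphic for $t\neq 0$ and finitely meromorphic at $t=0$. For $\mathbf{GT}$ this holds in the Hilbert–Schmidt norm.*

*Proof.* By Corollary 4, small values $t\ne0$ are regular. Choose an admissible graph $\mathcal C$ at $m_1$, and a smooth real function $\sigma$ with $\sigma(s)=\operatorname{sign}s$ for $|s|\ge1$. Let $\mathcal C_t$ be the curve
$$u=s+ih(s)-\sigma(s)\big(\tau(t)-\tau(0)\big)\qquad(s\in\mathbb R).\tag{16}$$
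By Lemma 3, it is an admissible graph at $t$ when $t$ is small.

Let $\beta_1,\dots,\beta_r$ be the distinct functions in $\mathcal U$ whose values at $m_1$ lie below $\mathcal C$ or below $-\mathcal C$. Number them so that $\operatorname{Im}\beta_j(0)$ is nondecreasing. For small $t\ne0$ the points $\beta_j(t)$ are distinct, and they form the set $F$ of $\mathcal C_t$.

Only finitely many functions in $\pm\mathcal U$ come near these points. The difference of two distinct such functions vanishes to finite order at $t=0$. Hence the number $\delta$ of $\mathcal C_t$ is at least $|t|^{n_0}$, for some integer $n_0\ge 1$. Choose integers
$$n_1>n_2>\dots>n_r>n_0.$$
Then $\rho(\beta_j(t))=|t|^{n_j}$ is a system of radii for small $t$. Let $\Gamma_t$ be the associated contour. We parametrize its circles by
$$u=\pm\beta_j(t)+t^{n_j}\zeta\qquad(|\zeta|=1).\tag{17}$$
With the measures $\cosh s\,ds$ and $|d\zeta|$, the parametrizations (16) and (17) identify $\mathcal H_{\Gamma_t}$ with a fixed Hilbert space, up to equivalence of norms.

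*The graph.* On $\mathcal C_t$ the functions $\mathsf t_a$, $A_a$ and $C_a$ are holomorphic in $t$, including at $t=0$. The same holds for $G_{ab}(u,u')$ if at least one variable lies on $\mathcal C_t$. Indeed, at $t=0$ the other variable lies on $\mathcal C$ or equals some $\pm\beta_j(0)$. In the first case (8) does not vanish, by (10). In the second case, $\beta_j(0)+i\Omega$ is contained in $\mathcal U(m_1)$, and $\beta_j(0)-i\Omega$ lies below both $\mathcal C$ and $-\mathcal C$. So again (8) does not vanish. In all these cases the estimates (14) are uniform in $t$.

*The circles.* Call a function of $(t,\zeta,\zeta')$ *tame* if it has a Laurent expansion in $t$, with finitely many negative terms, which converges uniformly for $|\zeta|=|\zeta'|=1$ and whose coefficients are Laurent polynomials in $\zeta,\zeta'$. Substituting (17) into a holomorphic function of $(t,u,u')$ gives a tame function without negative terms.

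There are finitely many scalar denominators to consider. They are the functions $\lambda\cosh u-k$, with $k\in P$, which vanish at $t=0$ on some circle, and the two factors of (8) on each pair of circles. Each has the form $g(t,\eta)$, where $g\not\equiv0$ is holomorphic near $(0,0)$ and does not depend on the $n_j$, and
$$\eta=t^{n_j}\zeta\qquad\text{or}\qquad\eta=t^{n_j}\zeta\mp t^{n_l}\zeta'.$$
Write
$$g(t,\eta)=\eta^\ell\big(g_0(t)+\eta\,g_1(t,\eta)\big),\qquad g_0\not\equiv0.$$
Increase $n_0$ so that it exceeds the vanishing orders of all the functions $g_0$. Then the bracket has a tame inverse, given by a geometric series.

If $\ell>0$ and $\eta$ is of the second kind, then $j\ne l$. Otherwise $\eta$, and hence (8), would vanish somewhere on $\Gamma_t\times\Gamma_t$. So $n_j\ne n_l$, and $\eta^{-1}$ is tame. Thus all the denominators have tame inverses.

Consider $\mathsf t_a$, $A_a$ and $C_a$ on a circle, and $G_{ab}$ on a pair of circles. Each is the sum of a holomorphic function and finitely many terms $\phi\cdot v\otimes v'$. Here $\phi$ is a tame scalar function, and $v,v'$ are holomorphic vector-valued functions of $(t,u,u')$. So each is tame, and its coefficients of negative order are Laurent polynomials whose coefficients are operators of finite rank.

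*Conclusion.* The three families are meromorphic in the stated norms. Negative powers of $t$ occur in $\mathbf{GT}$ and $\mathbf{AT}$ only when the integration variable lies on a circle. The corresponding coefficients factor through finitely many maps
$$g\longmapsto\Pi\oint\zeta^ng(\zeta)\,d\zeta,$$
with $\Pi$ of finite rank. The coefficients of negative order of $\mathbf C$ are finite sums of maps $f\mapsto\zeta^n\Pi f$, again with $\Pi$ of finite rank. All these operators have finite rank. ∎

### 3.3. Meromorphic extension of the resolvent

**Theorem 8.** *Let $d=1$, and let $H$ be any operator (1) satisfying (2). Then the germ of $(H+\lambda^2)^{-1}$ at $m_0$ extends to a finitely meromorphic family*
$$\widetilde R(m):L^2_{\rm comp}(\mathbb R^2)\to L^2_{\rm loc}(\mathbb R^2)$$
*on the whole Riemann surface $\mathcal M$. In particular, the resolvent extends meromorphically along every path in $\mathbb C\setminus(P\cup-P)$ starting at $\lambda_0$. On every sheet, it has a convergent Laurent expansion in $(\lambda-k)^{1/2}$, with finitely many negative terms, at each nonzero $k\in P\cup-P$.*

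*Proof.* By Proposition 6 and Lemma 7, the function $\mathcal D$ is well defined and holomorphic outside a closed discrete subset of $\mathcal M$.

Let $m$ be close to $m_0$, with $\lambda(m)$ real. Then the real line is a contour, and (15) is formed with the operators of Section 2.1. By Lemma 1 we have $\mathcal D(m)\ne0$ and
$$\chi R(-\lambda^2)\chi=\chi R_0(-\lambda^2)\chi-Q(m).\tag{18}$$
Since $\mathcal M$ is connected, $\mathcal D$ vanishes identically on no open set.

The theorem of Section 1.2 therefore applies to $1+\mathbf{GT}$ in each coordinate disc of Lemma 7. It shows that $Q$ is finitely meromorphic in that disc. By Proposition 6 these local extensions agree on overlaps. So $Q$ is finitely meromorphic on $\mathcal M$.

The kernel of $R_0(-\lambda^2)$ is $(2\pi)^{-1}K_0(\lambda|x-x'|)$, where $K_0$ is the modified Bessel function. Hence $\chi R_0\chi$ is an entire function of $\tau$. The right-hand side of (18) is thus the required extension. The extensions for different $\chi$ are compatible, by uniqueness of analytic continuation. ∎

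**Remark 1.** A bounded compactly supported three-body potential $V_0$ may be added to $H$. If $\chi V_0=V_0$, the new cut-off resolvent is $\chi\widetilde R\chi\,(1+V_0\widetilde R\chi)^{-1}$, and Section 1.2 applies again.

**Remark 2.** The function $\zeta=\sinh\beta$ satisfies $\zeta^2=(k/\lambda)^2-1$. For $z=i\lambda$ and $k=-(n+\frac12)$ this is the equation of the surface $\mathrm M_n$ of [HPP17a]. The potential occurring there is a multiple of $\sinh^{-2}$, which does not satisfy (2). So Theorem 8 does not contain the result of [HPP17a]. It shows that the same branching occurs without integrability.

**Corollary 9.** *Let $G/K$ be a Riemannian symmetric space of the noncompact type and of rank two, with $G$ complex. Let $L$ be its positive Laplacian, shifted so that its spectrum is $[0,\infty)$. Let $V$ be a $K$-invariant function whose restriction to a maximal flat $\mathfrak a$ is*
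$$\sum_{\alpha>0}V_\alpha(\alpha(x))\qquad(x\in\mathfrak a),$$
*where $\alpha$ runs over the positive roots and the real functions $V_\alpha$ satisfy (2). Then $(L+V+\lambda^2)^{-1}$, acting on $K$-invariant functions, extends finitely meromorphically to the corresponding surface $\mathcal M$.*

*Proof.* Restrict to $\mathfrak a$ and multiply by $\prod_{\alpha>0}\sinh\alpha$. Up to a constant, this is a unitary map from $L^2(G/K)^K$ onto the functions in $L^2(\mathfrak a)$ which are skew under the Weyl group. Since $G$ is complex, it transforms $L$ into the Euclidean operator $-\Delta$; see [He84, Chapter II, §3]. So $L+V$ becomes the restriction to skew functions of a Weyl group invariant operator (1) with $d=1$. Apply Theorem 8. ∎

### 3.4. The residue operators

The *resonances* of $H$ are the poles of $\widetilde R$ on $\mathcal M$. The next proposition shows in particular that they do not depend on the cut-off.

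**Proposition 10.** *Let $\widetilde R=\sum_jt^jY_j$ be the Laurent expansion at a point $m_1$, and set $\lambda_1=\lambda(m_1)$. For $j<0$, the operator $Y_j:L^2_{\rm comp}\to L^2_{\rm loc}$ has finite rank, equal to the rank of $\chi Y_j\chi$ for every $\chi$. Its range is annihilated by a power of $H+\lambda_1^2$.*

*Proof.* The proof of Theorem 8 gives a coordinate disc, and a bound on the order of the pole, which do not depend on $\chi$. So the expansion is well defined.

The identities $(H+\lambda^2)\widetilde R=1$ and $\widetilde R^t=\widetilde R$ persist under continuation. For $j<0$, the first shows that $(H+\lambda_1^2)Y_j$ is a linear combination of the $Y_l$ with $l<j$. This gives the last claim.

Since the potential is bounded, a solution of $(H+\lambda_1^2)f=0$ which vanishes on a ball vanishes identically [Hö85, Theorem 17.2.6]. By induction, the same holds for solutions of $(H+\lambda_1^2)^nf=0$. So multiplication by $\chi$ is injective on the range of $Y_j$. Using $Y_j^t=Y_j$, we obtain
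$$\operatorname{rank}Y_j=\operatorname{rank}\chi Y_j=\operatorname{rank}Y_j\chi=\operatorname{rank}\chi Y_j\chi<\infty.\qquad∎$$

## 4. A natural boundary in higher dimension

In this section $d\ge2$, $N=3$, and the $e_a$ make mutual angles $2\pi/3$. The three potentials are equal to one real, bounded, radial, compactly supported function $V$. We assume that $-\Delta+V$ has negative spectrum on $L^2(\mathbb R^d)$.

The lowest eigenvalue $\Sigma=-\kappa^2$, $\kappa>0$, is simple. It has a positive, radial, normalized eigenfunction $\psi$. Let $\Sigma'\in(\Sigma,0]$ be the bottom of the rest of the spectrum of $-\Delta+V$. We use the variable $q$ given by
$$E=q^2-\kappa^2 .$$
The physical sheet is $\operatorname{Im}q>0$. The energies in $(\Sigma,\Sigma')$ correspond to $0<q<q_1$, where $q_1=\sqrt{\Sigma'-\Sigma}$. Set
$$\mathcal O=\{q;\ -\sqrt3\,\kappa<\operatorname{Im}q<0\},\qquad I=-i\big[\kappa/\sqrt3,\ \sqrt3\,\kappa\big).$$
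The segment $I$ corresponds to $-4\kappa^2<E\le-\frac43\kappa^2$. The set $\mathcal O\setminus I$ is connected.

### 4.1. The exchange operator

The function $V\psi$ is radial and compactly supported. Hence there is an entire function $\mathsf F$ such that
$$\int e^{-i\langle\xi,x\rangle}V(x)\psi(x)\,dx=\mathsf F(\langle\xi,\xi\rangle),\qquad\widehat\psi(\xi)=-\frac{\mathsf F(\langle\xi,\xi\rangle)}{\langle\xi,\xi\rangle+\kappa^2}.\tag{19}$$

**Lemma 11.** *We have $\psi(x)\le Ce^{-\kappa|x|}$ and $\mathsf F(-\kappa^2)\ne0$.*

*Proof.* For large $r=|x|$, the function $\psi$ is a positive multiple of $r^{1-d/2}K_{d/2-1}(\kappa r)$. This gives the estimate, and shows that $\partial_r\psi<0$ for large $r$.

Let $\iota(x)$ be the mean of $e^{\kappa\langle n,x\rangle}$ over $n\in S^{d-1}$. This function is positive, radial and increasing, and $\Delta\iota=\kappa^2\iota$. Since $V\psi=(\Delta-\kappa^2)\psi$, Green's formula gives, for large $r$,
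$$\mathsf F(-\kappa^2)=\int V\psi\,\iota=\int_{|x|=r}(\iota\,\partial_r\psi-\psi\,\partial_r\iota)<0.\qquad∎$$

Let $\mathcal L=L^2(S^{d-1})^3$. For $\varphi\in\mathcal L$ set
$$(\Phi_a\varphi)(x)=\psi(x_a)\int_{S^{d-1}}e^{iq\langle n,y_a\rangle}\varphi_a(n)\,dn.$$
This function solves $(-\Delta+V(x_a)-E)\Phi_a\varphi=0$. Define
$$\Phi=\sum_a\Phi_a,\qquad(U\varphi)_a=\varepsilon_aw_a\Phi_a\varphi,\qquad(W\varphi)_a=w_a\sum_{b\ne a}\Phi_b\varphi.$$
For an operator $Y$ defined on $\mathcal L$, let $Y^\sharp$ be $Y^t$ followed by the antipodal map of the sphere.

If $e_b$ is the rotation of $e_a$ by $\pm2\pi/3$, then
$$y_a=\mp\frac{x_a+2x_b}{\sqrt3},\qquad y_b=\pm\frac{2x_a+x_b}{\sqrt3}.\tag{20}$$
On the support of $w_a$ we therefore have $|y_b|\le|x_b|/\sqrt3+C$. By Lemma 11, $W:\mathcal L\to\mathcal H$ is a holomorphic family of Hilbert–Schmidt operators for $|\operatorname{Im}q|<\sqrt3\,\kappa$.

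For $q$ near the real axis, define the *exchange operator* $Z=-U^\sharp W$ on $\mathcal L$. Its diagonal entries vanish. For $a\ne b$ its kernel is
$$-\int_X(V\psi)(x_a)\,\psi(x_b)\,e^{-iq\langle n,y_a\rangle+iq\langle n',y_b\rangle}\,dx.$$
Use $(x_a,x_b)$ as variables, so that $dx=(4/3)^{d/2}dx_a\,dx_b$. By (20), the integral is a product of the Fourier transforms of $V\psi$ and $\psi$. They are evaluated at $\mp q(n+2n')/\sqrt3$ and $\mp q(2n+n')/\sqrt3$, respectively. By (19), the kernel equals $z(q,\langle n,n'\rangle)$, where
$$z(q,\mu)=\Big(\frac43\Big)^{\frac d2-1}\,\frac{\mathsf F\big(q^2(5+4\mu)/3\big)^2}{q^2\,(\mu-\mu_0(q))},\qquad\mu_0(q)=-\frac54-\frac{3\kappa^2}{4q^2}.\tag{21}$$
For $q\in\mathcal O$, we have $\mu_0(q)\in[-1,1]$ exactly when $q\in I$. So (21) extends $Z$ to a holomorphic family of compact operators on $\mathcal O\setminus I$.

### 4.2. Extension to the second sheet

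For $q\in\mathcal O$ the energy $E$ lies in $\mathbb C\setminus[\Sigma,\infty)$. In the next statement, $R(E)$, $R_0$ and $\mathbf M$ denote the operators of Section 1.3 at this energy, on the physical sheet. Formulas of this type appear in [Mo97]. We give a proof in the domain we need.

**Proposition 12.** *The family $\mathbf M$ is finitely meromorphic on $\mathbb C\setminus[\Sigma,\infty)$. The resolvent $R(q^2-\kappa^2)$ extends meromorphically from $\operatorname{Im}q>0$, through $(0,q_1)$, to $\mathcal O\setminus I$. There the extension is*
$$\widetilde R(q)=R(E)+c\,\Psi S^{-1}\Psi^\sharp,\tag{22}$$
*where*
$$c=\tfrac i2(2\pi)^{1-d}q^{d-2},\qquad\Psi=R_0J^t\mathbf MW-\Phi,\qquad S=1-c\,(Z-W^\sharp\mathbf MW).\tag{23}$$

*Proof.* Fix $E_0\in(\Sigma,\Sigma')$ and $E_1\in(E_0,\Sigma')$. For small $\eta>0$ set $\mathcal H_\pm=e^{\pm\eta|x|}\mathcal H$.

For $\operatorname{Re}E<E_1$, the convolution kernel of $R_0(E)$ is dominated by that of $R_0(E_1)$, which is integrable and decays exponentially. If $a\ne b$, $x\in\operatorname{supp}w_a$ and $x'\in\operatorname{supp}w_b$, then $|x|+|x'|\le C(1+|x-x'|)$. Hence $e^{2\eta|x|}\mathbf Ge^{2\eta|x|}$ is bounded for small $\eta$. By Rellich's theorem, $\mathbf G:\mathcal H_+\to\mathcal H_-$ is compact. Its norm tends to $0$ as $\operatorname{Re}E\to-\infty$.

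In particular, $\mathbf G$ is compact on $\mathcal H$. By analyticity this holds for all $E\notin[\Sigma,\infty)$. The first claim follows from Section 1.2, and (4) holds on $\mathbb C\setminus[\Sigma,\infty)$ as an identity of meromorphic families.

Separating the ground state, we write
$$R_a(E)=\Pi_\psi\otimes(-\Delta_{y_a}-q^2)^{-1}+R'_a(E).$$
Here $\Pi_\psi$ is the projection onto $\psi$, and $R'_a$ is holomorphic on $L^2(X)$ for $\operatorname{Re}E<\Sigma'$. Regard the free resolvent of $\mathbb R^d$ as a map from $e^{-\eta|y|}L^2$ to $e^{\eta|y|}L^2$. It extends holomorphically to a disc around $E_0$ from each of the half-planes $\pm\operatorname{Im}E>0$. By Stone's formula, the difference of the two extensions has kernel $c\int_{S^{d-1}}e^{iq\langle n,y-y'\rangle}dn$. We thus obtain extensions $\mathbf T^\pm:\mathcal H_-\to\mathcal H_+$ of $\mathbf T$ with
$$\mathbf T^+=\mathbf T^--c\,UU^\sharp.$$

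By Section 1.2, applied on $\mathcal H_-$, the families $\mathbf M^\pm=\mathbf T^\pm(1+\mathbf{GT}^\pm)^{-1}$ are meromorphic near $E_0$. Inserting them in (4) gives meromorphic extensions $R^\pm$ of the resolvent from the two half-planes.

Near $E_0$ put $S'=1-c\,U^\sharp(1+\mathbf{GT}^-)^{-1}\mathbf GU$. Recall that $1+AB$ is invertible if and only if $1+BA$ is. Since
$$(1+\mathbf{GT}^-)^{-1}(1+\mathbf{GT}^+)=1-c\,(1+\mathbf{GT}^-)^{-1}\mathbf GUU^\sharp,$$
the operator $S'$ is invertible outside a discrete set. Applying $U^\sharp$ to this identity, we find
$$U^\sharp(1+\mathbf{GT}^+)^{-1}=S'^{-1}U^\sharp(1+\mathbf{GT}^-)^{-1}.$$
Consequently,
$$\begin{aligned}\mathbf M^+-\mathbf M^-&=(1+\mathbf T^-\mathbf G)^{-1}(\mathbf T^+-\mathbf T^-)(1+\mathbf{GT}^+)^{-1}\\&=-c\,(1-\mathbf M^-\mathbf G)\,U\,S'^{-1}\,U^\sharp\,(1-\mathbf{GM}^-).\end{aligned}\tag{24}$$

The differential equation for $\Phi_a\varphi$ gives $R_0w_a(U\varphi)_a=-\Phi_a\varphi$. Hence $R_0J^tU=-\Phi$ and $\mathbf GU=-W$. For $\operatorname{Im}E<0$ we have $\mathbf M^-=\mathbf M$ and $R^-=R(E)$. It follows that $S'=S$ and
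$$R_0J^t(1-\mathbf{MG})U=\Psi.\tag{25}$$
Now (4) and (24) show that $R^+$ is given by (22) in the lower half of the disc.

The families $\chi\Psi$ and $\Psi^\sharp\chi$ are meromorphic on $\mathcal O$. The family $S-1$ is finitely meromorphic and compact on $\mathcal O\setminus I$, and $S$ is invertible at some points. So the right-hand side of (22) is meromorphic on $\mathcal O\setminus I$. It does not depend on $E_0$. ∎

**Lemma 13.** *Let $q\in\mathcal O$, and suppose that $E$ is not a pole of $\mathbf M$. Then $\chi\Psi$ is injective for every $\chi$.*

*Proof.* First let $q$ be close to $(0,q_1)$, and put $g=(1-\mathbf{MG})U\varphi$. Then $g+\mathbf{TG}g=U\varphi$. Apply $1+\varepsilon_aw_aR_0w_a$ to the $a$-th component. This operator annihilates $(U\varphi)_a$. By (3) and (25) we obtain $g_a=-\varepsilon_aw_a\Psi\varphi$. Since $(-\Delta-E)\Psi\varphi=J^tg$, it follows that
$$(H-E)\Psi\varphi=0.$$
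By analyticity this holds throughout $\mathcal O$.

Suppose that $\chi\Psi\varphi=0$. Then $\Psi\varphi=0$ by unique continuation, so $\Phi\varphi\in L^2(X)$ by (23). Hence
$$w_a\Phi_a\varphi=w_a\Phi\varphi-(W\varphi)_a\in L^2(X).$$
Thus $\int e^{iq\langle n,y\rangle}\varphi_a(n)\,dn$ is a square integrable solution of $(\Delta+q^2)f=0$ on $\mathbb R^d$. It must vanish. Differentiating at $y=0$ shows that $\varphi_a$ is orthogonal to all polynomials. So $\varphi=0$. ∎

### 4.3. Partial waves

The group $S_3\times\mathrm O(d)$ acts on $X$, the first factor permuting the $e_a$. It also acts on $\mathcal H$ and $\mathcal L$, and all the operators above are equivariant.

Let $\mathcal Y_l\subset\mathcal L$ consist of the triples $(Y,Y,Y)$, where $Y$ is a spherical harmonic of degree $l$. This representation is irreducible and occurs once in $\mathcal L$. So $Z$, $W^\sharp\mathbf MW$ and $S$ act on it by scalars $Z_l$, $B_l$ and
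$$S_l=1-c\,(Z_l-B_l).$$
By the Funk–Hecke formula,
$$Z_l(q)=2\,|S^{d-2}|\int_{-1}^1z(q,\mu)\,P_l(\mu)\,(1-\mu^2)^{\frac{d-3}2}\,d\mu.\tag{26}$$
Here $P_l$ is the orthogonal polynomial of degree $l$ for the weight in (26), normalized by $P_l(1)=1$.

We need two classical facts. First, $|P_l|\le1$ on $[-1,1]$, so Bernstein's inequality gives $|P_l|\le C^l$ on each compact subset of $\mathbb C$. Second, by [Sz75, Theorem 8.21.7],
$$\lim_{l\to\infty}|P_l(\mu)|^{1/l}=\max_\pm\big|\mu\pm\sqrt{\mu^2-1}\big|>1\qquad(\mu\notin[-1,1]).\tag{27}$$

Call an open disc $D$ *good* if it is centered on $I$, its closure lies in $\mathcal O$, and its closure contains neither $-i\kappa/\sqrt3$ nor a pole of $\mathbf M(q^2-\kappa^2)$. The segment $I$ cuts a good disc into two open halves.

**Lemma 14.** *Let $D$ be a good disc, and let $D^+$ be either of its halves. Each $S_l$ extends from $D^+$ to a holomorphic function $\widetilde S_l$ on $D$. For all sufficiently large $l$, the function $\widetilde S_l$ has a zero in $D$.*

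*Proof.* Let $D^-$ be the other half. The map $\mu_0$ sends $D^+$ and $D^-$ into opposite half-planes, and it sends $\overline D\cap I$ into $(-1,1)$. In (26), replace $[-1,1]$ by a fixed arc from $-1$ to $1$ which runs in the half-plane containing $\mu_0(D^-)$ and passes around $\mu_0(\overline{D^-})$. This does not change $Z_l$ on $D^+$. It defines a holomorphic extension $\widetilde Z_l$ to $D$, with $|\widetilde Z_l|\le C^{l+1}$.

By the residue theorem and (21), on $D^-$ we have
$$\widetilde Z_l(q)=Z_l(q)+c'\,q^{-2}\,\mathsf F(-\kappa^2)^2\,\big(1-\mu_0(q)^2\big)^{\frac{d-3}2}P_l(\mu_0(q)).\tag{28}$$
The constant $c'\ne0$ does not depend on $l$ or $q$.

The functions $B_l$ are holomorphic and uniformly bounded on $D$. So $\widetilde S_l=1-c(\widetilde Z_l-B_l)$ is holomorphic on $D$, and the functions
$$v_l=l^{-1}\log|\widetilde S_l|\qquad(l\geq 1)$$
are uniformly bounded above.

The operators $Z$ and $W^\sharp\mathbf MW$ are compact. Hence $Z_l(q)$ and $B_l(q)$ tend to $0$ for every $q\in D^+\cup D^-$. Thus $v_l\to0$ on $D^+$. On the other hand, (27), (28) and Lemma 11 show that $v_l$ has a strictly positive limit at every point of $D^-$.

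Suppose that infinitely many $\widetilde S_l$ have no zero in $D$. The corresponding $v_l$ are harmonic. By Harnack's theorem, a subsequence converges locally uniformly to a harmonic function on $D$. This function vanishes on $D^+$ and is positive on $D^-$, which is impossible. ∎

The last step is the argument behind Jentzsch's theorem on the zeros of partial sums of a power series.

### 4.4. The natural boundary

**Theorem 15.** *Let $d\ge2$, and let $H$ be the Hamiltonian of three identical particles in $\mathbb R^d$ with a real, bounded, radial, compactly supported pair potential. Suppose that the two-body ground state energy is $-\kappa^2<0$. Let $\widetilde R$ be the extension of the resolvent to $\mathcal O\setminus I$, and let $\chi$ be the characteristic function of any ball $\mathsf B$ centered at the origin.*

*(a) The family $\chi\widetilde R\chi$ has no meromorphic extension through any point of $I$, from either side.*

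*(b) The same holds for the scalar function $(\widetilde R(q)f,f)_{L^2}$, for all $f$ in a dense $G_\delta$ subset of $L^2(\mathsf B)$.*

*Proof.* (a) Suppose that there is a meromorphic extension through some point of $I$. Poles are isolated, so there is a good disc $D$ such that $\chi\widetilde R\chi$ extends holomorphically from a half $D^+$ to $D$. By (4), $R(E)$ is holomorphic on $D$. By (22), the family $\chi\Psi S^{-1}\Psi^\sharp\chi$ therefore extends from $D^+$ to a holomorphic family $\Theta$ on $D$.

Let $\Pi_l$ denote the projection onto the isotypic component of type $\mathcal Y_l$, both in $\mathcal L$ and in $L^2(\mathsf B)$. Equivariance gives
$$\widetilde S_l\,\Theta\,\Pi_l=\chi\Psi\,\Pi_l\,\Psi^\sharp\chi\tag{29}$$
on $D^+$. Both sides are holomorphic on $D$, so (29) holds on $D$.

Let $(\varphi_j)$ be a real orthonormal basis of $\mathcal Y_l$. The right-hand side of (29) has kernel
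$$(-1)^l\sum_j(\chi\Psi\varphi_j)(x)\,(\chi\Psi\varphi_j)(x').$$
By Lemma 13, the functions $\chi\Psi\varphi_j$ are linearly independent at every $q\in D$. So this kernel is never zero. Hence no $\widetilde S_l$ vanishes in $D$, contrary to Lemma 14.

(b) Write $g_f(q)=(\widetilde R(q)f,f)_{L^2}$. Fix a good disc $D$ with rational radius and center in $i\mathbb Q$, a half $D^+$ and an integer $n$. Let $\mathcal F$ be the set of those $f$ for which $g_f$ extends from $D^+$ to a holomorphic function on $D$ bounded by $n$. By Montel's theorem, $\mathcal F$ is closed.

Suppose that $\mathcal F$ has an interior point $f_0$. We have $2g_f=g_{f_0+f}+g_{f_0-f}-2g_{f_0}$. By polarization, every function $(\widetilde Rf,f')_{L^2}$ then extends holomorphically to $D$, with a bound $C\|f\|\|f'\|$. So $\chi\widetilde R\chi$ extends holomorphically to $D$, which contradicts (a).

Thus the countably many sets $\mathcal F$ are closed and nowhere dense. Their union contains every $f$ for which $g_f$ extends meromorphically through some point of $I$. The claim follows from Baire's theorem. ∎

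**Remark 3.** The proof uses only functions invariant under $S_3$. So Theorem 15 also holds for the restriction of $H$ to three bosons.

**Remark 4.** We have not determined whether the natural boundary continues along $E<-4\kappa^2$. Nor do we know whether Theorem 8 has an analogue for four or more particles on a line.
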